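\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Pp}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}{Remark}[section]
\setlist[enumerate]{label=\textup{(\roman*)},itemsep=2pt}

\begin{document}
\title{\Large\bfseries Propagation of chaos for Vlasov--Riesz--Fokker--Planck
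systems: all locally integrable forces and optimal exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $N$ particles on $\T^d$ or $\R^d$ with velocity noise and an
unregularized repulsive potential of singularity $|x|^{-s}$. For product initial
data we prove propagation of chaos in total variation for all $d\ge2$ and
$0<s<d-1$; earlier results required $s<d/2$. The estimate holds as long as the
limiting field is bounded, has an exponent independent of time, and is linear in
the order of the marginal. For the three-dimensional
Vlasov--Poisson--Fokker--Planck equation we obtain every rate $N^{-b}$ with $b<1$
on every finite interval, and we show that the exponent $1$ is optimal. If
$d\ge3$ and the particles are conditioned to start more than $N^{-1/s}$ apart,
we identify the optimal exponent $\min\{1,(d-1-s)/s\}$ in the whole range of $s$.
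\end{abstract}

\section{Introduction}

This paper concerns the mean-field limit of kinetic particles with repulsive
Riesz interactions and no cutoff. We establish the limit whenever the force is
locally integrable, and we determine how binary collisions restrict its rate.

\subsection{Model and main results}

Fix $d\ge2$, $0<s<d-1$, $\sigma>0$, $c_s>0$ and $\mathcal D\in\{\T^d,\R^d\}$.
On $\R^d$ the potential is $\phi(x)=c_s|x|^{-s}$. On $\T^d$, where $|x|$ denotes
the distance to the origin, $\phi$ is positive, even and smooth off the origin,
and $\phi-c_s|x|^{-s}$ is smooth near the origin. With $K=-\nabla\phi$, the
particles $Z_i=(X_i,V_i)$ solve
\begin{equation}\label{eq:sde}
 \dd X_i=V_i\dd t,\qquad
 \dd V_i=\frac1N\sum_{j\ne i}K(X_i-X_j)\dd t+\sqrt{2\sigma}\dd B_i,
 \qquad 1\le i\le N.
\end{equation}
The Brownian motions are independent of each other and of the initial state.
From distinct positions, \eqref{eq:sde} has a pathwise unique global strong
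solution without collisions \cite[Proposition~4.2]{JW1}. The limiting equation is
\begin{equation}\label{eq:pde}
 \partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=\sigma\Delta_vf,\qquad
 E=K*\rho_f,\qquad \rho_f=\int f\dd v.
\end{equation}
Put $\langle x\rangle=(1+|x|^2)^{1/2}$ on $\R^d$ and $\langle x\rangle=1$ on $\T^d$.

\begin{assumption}[Limiting solution]\label{ass}
The probability densities $f\in C([0,T];L^1)$ solve \eqref{eq:pde} in
distributions, the field $E$ is bounded on $[0,T]\times\mathcal D$, and
$f_0\le C_0\langle x\rangle^{-\nu}e^{-a_0|v|^2}$ for some $\nu>d$ and $a_0,C_0>0$.
\end{assumption}

This is weaker than the hypothesis of \cite{JW1,JW2}, since it involves no
derivative of $f$ or $E$. Let $F_{N,k}(t)$ be the $k$-particle marginal of
\eqref{eq:sde} with initial law $f_0^{\otimes N}$. Total variation is measured by
the norm $\|\cdot\|_1$. We set
\[
 \kappa=d-1-s,\qquad r_N=N^{-1/s},\qquad
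 a_*=\min\Bigl\{\frac12,\frac\kappa d\Bigr\},\qquad
 b_*=\min\Bigl\{1,\frac\kappa s\Bigr\}.
\]

\begin{theorem}[Propagation of chaos in the full range]\label{thm:full}
Let $d\ge2$ and $0<s<d-1$, and let Assumption~\ref{ass} hold. For every $b<a_*$
there is $C$ such that
\[
 \sup_{t\le T}\|F_{N,k}(t)-f_t^{\otimes k}\|_1\le CkN^{-b},\qquad 1\le k\le N.
\]
\end{theorem}

\begin{theorem}[Higher rate for a fixed marginal]\label{thm:product}
Suppose in addition that $d\ge3$. For every $k$ and every
$b<\min\{b_*,\,a_*+(d/s-2)_+\}$ there is $C_k$ such that
\[
 \sup_{t\le T}\|F_{N,k}(t)-f_t^{\otimes k}\|_1\le C_kN^{-b},\qquad N\ge k.
\]
\end{theorem}

\subsection{The three-dimensional VPFP equation}

For $d=3$ and $s=1$, Theorem~\ref{thm:product} allows every $b<1$ in both
geometries. On $\R^3$, Bouchut \cite{Bo} proved that a nonnegative datum in
$L^1\cap L^\infty$ with a finite velocity moment of some order greater than $6$
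generates a global solution in $C([0,\infty);L^1)$ whose field is bounded on
bounded time intervals. We therefore obtain the following statement.

\begin{corollary}[3D VPFP]\label{cor:coulomb}
Let $\mathcal D=\R^3$ and $s=1$, and let $f_0$ be a probability density with
$f_0\le C_0\langle x\rangle^{-\nu}e^{-a_0|v|^2}$, $\nu>3$. For all $T<\infty$,
$b<1$ and $k\ge1$,
\[
 \sup_{t\le T}\|F_{N,k}(t)-f_t^{\otimes k}\|_1\le C_{T,b,k}N^{-b}.
\]
\end{corollary}

By Theorem~\ref{thm:lower}(i) below, this is false for every $b>1$.

\subsection{Separated initial data and optimality}

The energy $\phi/N$ of a pair is of order one at distance $r_N$. As in the
derivation of the Boltzmann equation \cite{GST}, one may exclude closer pairs at
the initial time. For large $N$, define the probability density
\[
 Q_N^0=\mathcal Z_N^{-1}f_0^{\otimes N}\prod_{i<j}\ind_{\{|x_i-x_j|>r_N\}},
\]
and let $Q_{N,k}(t)$ be the marginals of the same system \eqref{eq:sde} started
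from $Q_N^0$.

\begin{theorem}[Separated initial data]\label{thm:sep}
Let $d\ge3$ and $0<s<d-1$, and let Assumption~\ref{ass} hold. For every $k$ and
every $b<b_*$ there is $C_k$ such that
$\sup_{t\le T}\|Q_{N,k}(t)-f_t^{\otimes k}\|_1\le C_kN^{-b}$.
\end{theorem}

\begin{theorem}[Lower bounds]\label{thm:lower}
Let Assumption~\ref{ass} hold.
\begin{enumerate}
\item If $\int|v|^2f_t<\int|v|^2f_0+2d\sigma t$ for some $t\le T$, then
\[
 \liminf_{N\to\infty}\,N\log N\,\|F_{N,2}(t)-f_t^{\otimes2}\|_1>0.
\]
\item Let $d\ge3$ and $(d-1)/2<s<d-1$. Suppose that $f_0$ is continuous,
vanishes for $|v|\ge1$, and satisfies $f_0(0,v)>0$ for $|v|<1$. Then, for every
$b>\kappa/s$,
\[
 N^b\sup_{t\le T}\|Q_{N,1}(t)-f_t\|_1\longrightarrow\infty.
\]
\end{enumerate}
If $s<d/2$, both statements hold for both initial laws.
\end{theorem}

\begin{remark}
The hypothesis of (i) holds for small $t$ if $\int v\cdot E(0,x)f_0<0$. An
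example is $f_0=\pi^{-d/2}\rho_0(x)\exp(-|v+K*\rho_0(x)|^2)$, with $\rho_0$
smooth and supported in a small ball. This datum, and smooth compactly supported
data as in (ii), satisfy Assumption~\ref{ass} for some $T>0$ by
\cite[Proposition~B.1]{JW1}. Hence the exponent $b_*$ in Theorem~\ref{thm:sep}
is optimal for all $d\ge3$ and $0<s<d-1$. It tends to zero as $s\uparrow d-1$,
where one reaches the Boltzmann--Grad relation $Nr_N^{d-1}=1$.
\end{remark}

\begin{remark}[What is not proved]
For product data, Theorem~\ref{thm:product} reaches $b_*$ when
$a_*+d/s-2\ge b_*$. This includes $s\le d/3$, and also $s(s+1)\le d$ when
$d\in\{3,4\}$. For the remaining $s$, and for $d=2$, we do not determine the
optimal exponent for product data. We do not treat the endpoint $b=b_*$, and all
our upper bounds use $\sigma>0$.
\end{remark}

\subsection{Relation to previous work}

For regular or bounded interactions, the marginals are known to converge at rate
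$N^{-1}$; see \cite{PPS,Du,La}. For singular kinetic systems, Bresch, Jabin and
Soler \cite{BJS} introduced $L^q$ estimates for the BBGKY hierarchy weighted by
the internal energy. Feng and Wang \cite{FW} applied them to product data with
$s<d/2$ and obtained weak convergence for short times.

The closest results are due to Jiang and Wu. For $s<d/2$, $q\ge2$ and
$q>d/\kappa$, they proved in \cite{JW1} the short-time bound
$C^k(N^{-1/q}+N^{2-d/s})$. For the Coulomb force in dimension three this gives
$b<1/3$. They also treated $s<d-1$, for short times and with exponent at most
$1/q$, for correlated data obeying pointwise energy bounds. In \cite{JW2} they
reached every finite time for $s<d/2$, with $1/q$ replaced by $e^{-c_TT}/q$.
Theorem~\ref{thm:full} removes the condition $s<d/2$, the term $N^{2-d/s}$, the
decay of the exponent with $T$, and the exponential growth in $k$.
Theorem~\ref{thm:product} gives an exponent strictly larger than every admissible
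$1/q$ whenever $d\ge3$ and $s<d/2$.

The duality method of \cite{BDJ} covers square-integrable forces of either sign,
with or without noise; quantitative estimates are given in \cite{KJ}. It was
extended, without a rate for the marginals, by Duerinckx and Jabin \cite{DJ2} and
by Nam and Nguyen \cite{NN}. The latter reach $s<(d-1)/2$ through the dispersion
of free transport, which we also use in Lemma~\ref{lem:loop}. Interactions in a
kinetic Kato class are treated in \cite{HZZ}.

Several of our tools come from these and related works.
Proposition~\ref{prop:apriori} combines the estimate of \cite{BJS}, the weights
of \cite{JW1}, and the bounded modification of the far force from \cite{JW2}. The
event $\cA$ in Lemma~\ref{lem:initial} is a variant of the conditioning event of
\cite{JW1}. Correlation errors and their hierarchy are taken from \cite{PS,PPS};
they are applied to square-integrable forces in \cite{DJ1}. For smooth forces,
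\cite{BDM} also upgrades rough moment bounds through the hierarchy.

\subsection{Outline of the proof}

\begin{enumerate}[leftmargin=*]
\item \emph{Decomposition of the initial law.} For $s>d/2$ a typical initial
configuration contains many pairs closer than $r_N$, so they cannot be removed by
conditioning. We sort configurations by the total energy $H$ of these pairs. The
weighted bounds then lose a factor $e^{CH}$, which is harmless for marginals of
order $k\ge H$. Those marginals show that at any given time all but about $H$
particles are well distributed (Section~\ref{sec:weighted}).
\item \emph{Stability of the empirical measure.} We switch off a particle while
it is within distance of order $r_N$ of another. Each exceptional particle then
costs $1/(Nr_N)$, and a linear Gronwall inequality proves Theorem~\ref{thm:full}
(Section~\ref{sec:full}).
\item \emph{Correlation errors.} We subtract from each correlation error the
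term created by direct pair interactions. Its effect on the rest of the hierarchy
is of order $N^{-b_*}$. Step (ii) closes the hierarchy at a finite level
(Section~\ref{sec:sharp}).
\item \emph{Lower bounds.} These come from conservation of momentum and from
velocities that only a hard collision can produce (Section~\ref{sec:lower}).
\end{enumerate}
The approximation arguments at fixed $N$ are given in Appendix~\ref{app}.

\paragraph{Conventions.} We fix a small $\eps>0$ and even integers
\begin{equation}\label{eq:pq}
 p\ge\max\{4,\,2d/(s\eps),\,2d/\kappa\},\qquad q\ge2pd/\kappa,
\end{equation}
with conjugate exponents $p',q'$. Constants $C,c>0$ may depend on the data and on
$\eps$, but not on $N,k,t$ or the parameter $H$ below; $C_k$ may depend on $k$.
We may assume that $N$ is large. The notation $A\lesssim B$ means
$A\le CN^{C_*\eps}B$ with $C_*$ depending only on $d,s$. A quantity is
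\emph{negligible} if it is $O(N^{-n})$ for every $n$, uniformly in $t$ and $H$,
and an event is negligible if its probability is. Finally,
$\theta_N=Nr_N^d=N^{1-d/s}$ and $\Delta_N=N^{-b_*}\ge\theta_N$.

\section{Weighted estimates and exceptional particles}\label{sec:weighted}

In Sections~\ref{sec:weighted} and~\ref{sec:full}, the initial law is either
$f_0^{\otimes N}$ or $Q_N^0$.

\subsection{Gaussian bounds and weighted norms}

Let $S_\tau$ be the forward semigroup of
$\partial_t+v\cdot\nabla_x-\sigma\Delta_v$, and let $\bar S_\tau$ be the one with
$2\sigma$ in place of $\sigma$. The same symbols denote their tensor powers.
Their explicit Gaussian kernels, periodized on the torus, satisfy
\begin{equation}\label{eq:gauss}
 |\nabla_v^i\nabla_x^j\mathsf k_\tau|\le C_{ij}\tau^{-(i+3j)/2}\,\bar{\mathsf k}_\tau,
 \qquad \bar{\mathsf k}_\tau\le C\tau^{-2d},\qquad 0<\tau\le T,
\end{equation}
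where the derivatives may act on either argument. Moreover,
\begin{equation}\label{eq:comm}
 S_\tau\nabla_v=(\nabla_v+\tau\nabla_x)S_\tau,\qquad
 \nabla_vS_\tau^*=S_\tau^*(\nabla_v+\tau\nabla_x).
\end{equation}
Let $P_{u,t}$ be the Markov propagator of the linear equation with the given
field $E$. It is obtained by iterating
$P_{u,t}=S_{t-u}-\int_u^tS_{t-w}\nabla_v\cdot(E_wP_{u,w})\dd w$. With $\tau=t-u$,
the kernel of the $n$th term is bounded by
$C^{n+1}(n!)^{-1/2}\tau^{n/2}\bar{\mathsf k}_\tau$, and a derivative in the
initial velocity costs $\tau^{-1/2}$. Using also \eqref{eq:comm} for $n=0$, we get
\begin{equation}\label{eq:P}
 f_t=P_{0,t}f_0\le C\bar S_tf_0,\qquad
 |\nabla_vP_{u,t}^*\psi|\le C\min\bigl\{\tau^{-1/2}\bar S_\tau^*|\psi|,\
 \bar S_\tau^*(|\psi|+|\nabla\psi|)\bigr\}.
\end{equation}
For $\mathfrak m_\beta=\langle x\rangle^{-\nu}e^{-\beta|v|^2}$, the inequality
$\langle x+y\rangle\le2\langle x\rangle\langle y\rangle$ gives
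\begin{equation}\label{eq:mbeta}
 c\,\mathfrak m_{2\beta}\le\bar S_t\mathfrak m_\beta\le C\mathfrak m_{\beta'},
 \qquad t\le T,
\end{equation}
for some $\beta'>0$. In particular, $\rho_f$ is bounded.

For a positive weight $\mathsf a$, set
$\|g\|_{p,\mathsf a}=(\int|g/\mathsf a|^p\mathsf a)^{1/p}$. This norm decreases
when $\mathsf a$ increases. If a positive linear operator $\mathsf T$ has norm at
most $B$ from $L^1$ to $L^1$ and $\mathsf T\mathsf a\le A\mathsf b$, then
\begin{equation}\label{eq:schur}
 \|\mathsf Tg\|_{p,\mathsf b}\le A^{1/p'}B^{1/p}\|g\|_{p,\mathsf a},
\end{equation}
because $|\mathsf Tg|^p\le(\mathsf T\mathsf a)^{p-1}\mathsf T(|g|^p\mathsf a^{1-p})$.

\subsection{Decomposition of the initial law}

Let $\pi_i$ be the conditional density of $Z_i(0)$ given $Z_1(0),\dots,Z_{i-1}(0)$.

\begin{lemma}\label{lem:initial}
We have $\pi_i\le(1+C\theta_N)f_0$, hence $\|\pi_i-f_0\|_1\le C\theta_N$, and
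\begin{equation}\label{eq:Q0}
 |Q_{N,k}^0-f_0^{\otimes k}|\le
 C_k\Bigl(\theta_N+\sum_{j<l}\ind_{\{|x_j-x_l|\le r_N\}}\Bigr)f_0^{\otimes k}.
\end{equation}
There is $R$ such that the initial event
\[
 \cA=\Bigl\{\max_i\frac1N\sum_{j\ne i}\phi(X_i-X_j)\ind_{\{|X_i-X_j|>r_N\}}\le R\Bigr\}
\]
satisfies $\Pp(\cA^c)\le CN^{-p}$.
\end{lemma}

\begin{proof}
Under $Q_N^0$, the law of one particle given all the others is $f_0$ conditioned
on a set of $f_0$-measure at least $1-C\theta_N$. Averaging gives the upper bound,
for conditioning on any set of other particles. Given $Z_1,\dots,Z_{i-1}$, the
probability that some $X_j$ with $j>i$ lies within $r_N$ of a point $x$ is thus at
most $C\theta_N$. Therefore $\pi_i\ge(1-C\theta_N)f_0$ at distance more than $r_N$
from $X_1,\dots,X_{i-1}$, and \eqref{eq:Q0} follows.

The summands $y_j=N^{-1}\phi(X_1-X_j)\ind_{\{|X_1-X_j|>r_N\}}$ are bounded by a
constant $c_1$. Distinguishing $\lambda y_j\le1$ from $\lambda y_j>1$ gives
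\[
 \E[e^{\lambda y_j}\mid Z_1,\dots,Z_{j-1}]
 \le1+C\lambda/N+Ce^{c_1\lambda}(\lambda/N)^{d/s}.
\]
Take $\lambda=c_2\log N$ with $0<c_1c_2<d/s-1$. Then
$\Pp(\sum_jy_j>R)\le Ce^{-(R-C)\lambda}$, and a union bound concludes.
\end{proof}

The initial energy of the close pairs is
\[
 \mathcal H=\frac1N\sum_{i\ne j}\phi(X_i-X_j)\ind_{\{|X_i-X_j|\le r_N\}}.
\]
It is either zero or at least some $c_0>0$, and $\E\mathcal H\le CN\theta_N$. We
partition $\cA$ into the symmetric events
\[
 \cA_1=\cA\cap\{\mathcal H=0\},\qquad
 \cA_H=\cA\cap\{H/2\le\mathcal H/c_0<H\},\quad H=2,4,8,\dots
\]
Then, for every set $I$ of particles,
\begin{equation}\label{eq:layers}
 \sum_{H\ge2}H\,\Pp(\cA_H)\le CN\theta_N,\qquad
 \frac1N\sum_{i\ne j\in I}\phi(X_i(0)-X_j(0))\le R|I|+c_0H\quad\text{on }\cA_H.
\end{equation}

\subsection{Weighted bounds for a modified system}

Let $\chi$ be smooth and radial with $\ind_{B_1}\le\chi\le\ind_{B_2}$. For dyadic
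$r$, set $\phi_r=\phi\chi(\cdot/r)$ and $K^{\le r}=-\nabla\phi_r$; on the torus,
set instead $K^{\le r}=K$ when $r>1/8$. Write $K^{>r}=K-K^{\le r}$ and
$K_r=K^{\le r}-K^{\le r/2}$. Sums over $r$ are dyadic. The kernel $K_r$ is
supported in $\{r/2\le|x|\le Cr\}$, and
\[
 |\nabla^jK_r|\le C_jr^{-s-1-j},\qquad \sum_r|K_r|\le C\bar K,\qquad
 \bar K(x):=|x|^{-s-1}.
\]
Let $L=1+\sup_t\sum_r\||K_r|*\rho_f(t)\|_\infty<\infty$. Choose
$\Pi\in C_c^\infty(\R^d;\R^d)$ equal to the identity on $\{|y|\le L\}$. Following
\cite{JW2}, for a dyadic $\delta\le1/8$ we replace the force in \eqref{eq:sde} by
\begin{equation}\label{eq:modified}
 \frac1N\sum_{j\ne i}K^{\le\delta}(X_i-X_j)+\Pi\bigl(K^{>\delta}*\mu_t(X_i)\bigr),
 \qquad \mu_t=\frac1N\sum_j\delta_{Z_j(t)}.
\end{equation}
Convolutions act on the position marginal. From now on, $Z_i(t)$ denotes this
modified system, and $G_k^H(t)$ is the density of
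$\Pp(\cA_H,\,(Z_1,\dots,Z_k)(t)\in\cdot\,)$. Define
\[
 e_k=\sum_{i\le k}|v_i|^2+\frac1N\sum_{i\ne j\le k}\phi_\delta(x_i-x_j),\qquad
 M_k(t)=e^{-\beta(t)e_k}\prod_{i\le k}\langle x_i\rangle^{-\nu},
\]
where $\dot\beta=-(4\sigma+1)\beta^2$ and $\beta(0)=a_0$.

\begin{proposition}\label{prop:apriori}
There is $\delta$, independent of $N$ and $H$, such that
$\|G_k^H(t)\|_{q,M_k(t)}\le e^{CH}C^k$ for $t\le T$ and $k\le N$. Consequently,
for every measurable set $A$,
\begin{equation}\label{eq:prob}
 \Pp\bigl(\cA_H,\,(Z_1,\dots,Z_k)(t)\in A\bigr)
 \le e^{CH}C^k\Bigl(\int_AM_k(t)\Bigr)^{1/q'}.
\end{equation}
\end{proposition}

\begin{proof}
The constants in this proof do not depend on $\delta$. Let
\[
 \mathcal P_k=\partial_t+\sum_{i\le k}(v_i\cdot\nabla_{x_i}-\sigma\Delta_{v_i})
 +\frac1N\sum_{i\ne j\le k}K^{\le\delta}(x_i-x_j)\cdot\nabla_{v_i}.
\]
Its transport part annihilates $e_k$, so
$\mathcal P_kM_k\ge M_k\sum_i(\beta^2|v_i|^2-\nu|v_i|)\ge-CkM_k$. Suppose that
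$\mathcal P_kg=-\sum_i\nabla_{v_i}\cdot\mathcal F_i$, and put $h=g/M_k$. Then
\[
 \frac{\mathrm d}{\mathrm dt}\int h^qM_k=-(q-1)\int h^q\mathcal P_kM_k
 +q(q-1)\sum_i\int h^{q-2}\bigl(\nabla_{v_i}h\cdot\mathcal F_i
 -\sigma|\nabla_{v_i}h|^2M_k\bigr).
\]
The inequalities of Young and H\"older give
\begin{equation}\label{eq:energy}
 \frac{\mathrm d}{\mathrm dt}\|g\|_{q,M_k}^2
 \le Ck\|g\|_{q,M_k}^2+C\sum_i\|\mathcal F_i\|_{q,M_k}^2.
\end{equation}
For $g=G_k^H$, the BBGKY fluxes satisfy
\[
 |\mathcal F_i|\le\|\Pi\|_\infty G_k^H
 +\int|K^{\le\delta}(x_i-x_{k+1})|\,G_{k+1}^H\dd z_{k+1},
\]
with no integral when $k=N$. Since $M_{k+1}\le M_k\otimes\mathfrak m_{\beta(T)}$,
H\"older's inequality bounds the norm of the integral by
$C\|K^{\le\delta}\|_{L^{q'}}\|G_{k+1}^H\|_{q,M_{k+1}}$. Here
$\|K^{\le\delta}\|_{L^{q'}}\le C\delta^{\kappa/2}$.

By Lemma~\ref{lem:initial} and \eqref{eq:layers},
$G_k^H(0)\le e^{a_0c_0H}C^kM_k(0)$. Thus
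$y_k=e^{-2a_0c_0H}\|G_k^H\|_{q,M_k}^2$ satisfies, for some constant $A$,
\[
 \dot y_k\le Ak\,y_k+A\delta^\kappa k\,y_{k+1},\qquad y_k(0)\le A^k,\qquad y_{N+1}=0.
\]
Choose $\delta$ so that $A^2\delta^\kappa e^{(A+1)T}\le1$. Downward induction on
$k$ gives $y_k(t)\le(Ae^{(A+1)t})^k$. H\"older's inequality gives \eqref{eq:prob}.
\end{proof}

This value of $\delta$ is fixed from now on, and constants may depend on it.

\subsection{Exceptional particles}

Let $\ell$ be the dyadic number in $[N^{-1/d},2N^{-1/d})$. Write
$d_i=\min_{j\ne i}|X_i-X_j|$, and let $e_I$ be the energy $e_{|I|}$ of the
particles in $I$.

\begin{lemma}\label{lem:exceptional}
Fix $t\le T$ and $H\le N$. There is a negligible event $\mathcal N_t$ such that
the following hold at time $t$ on $\cA_H\setminus\mathcal N_t$.
\begin{enumerate}
\item $e_I\lesssim|I|+H$ for every $I\subset\{1,\dots,N\}$.
\item $\#\{i:d_i\le r\}\lesssim N^2r^d+H$ for $r_N\le r\le1$.
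\item There is a set $\cB$ with $|\cB|\lesssim H$ such that every ball of radius
$r\ge\ell$ contains at most $CNr^{d/q'}$ of the points $X_i$, $i\notin\cB$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:prob}, $\Pp(\cA_H,\,e_I>y)\le e^{CH}C^{|I|}e^{-cy}$. Take
$y=C'(|I|\log N+H)+\log^2N$ with $C'$ large, and sum over $I$.

(ii) It suffices to treat the $O(\log N)$ dyadic radii. Choose a maximal family of
disjoint pairs at distance at most $r$. The other particles with $d_i\le r$ are
$r$-separated, and each lies within $r$ of a chosen particle. Hence
$\#\{i:d_i\le r\}$ is at most $C$ times the number of pairs. By \eqref{eq:prob},
the probability that $\cA_H$ occurs and there are $n$ such pairs is at most
$e^{CH}(CN^2r^{d/q'}/n)^n$. This is negligible for
$n\ge C'(N^2r^{d/q'}+H)+\log^2N$, and $r^{d/q'}\lesssim r^d$ by \eqref{eq:pq}.

(iii) Fix a dyadic $r\in[\ell,1]$. Call a dyadic cube of side $r$ crowded if it
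contains more than $n=ANr^{d/q'}$ particles, where $A\ge1$. Note that
$n\ge N^{1/q}\ge\log N\ge2$. Suppose that exactly $k\ge1$ particles lie in crowded
cubes. Then there are $j\le k/n$ of them such that each of the other $k-j$ shares
a cube with one of these $j$. By \eqref{eq:prob} and $jr^{d/q'}\le k/(AN)$, the
probability of this event on $\cA_H$ is at most
\[
 e^{CH}\sum_{j\le k/n}\binom NkC^k(jr^{d/q'})^{k-j}
 \le e^{CH}\sum_{j\le k/n}C^kA^{-(k-j)}N^j\le e^{CH-k}.
\]
In the last step we used $N^j\le e^k$ and $k-j\ge k/2$, and took $A$ large. Thus
$k\le CH+\log^2N$ outside a negligible event. Let $\cB$ consist of the particles
lying in a crowded cube at some scale.
\end{proof}

\section{Proof of the estimate in the full range}\label{sec:full}

\subsection{Decomposition of the empirical measure}

For $\lambda\in[r_N,\ell]$, let $w_i=\min\{1,(d_i/\lambda-1)_+\}$. For
$\lambda=0$, let $w_i=1$. These weights are Lipschitz in time along each path. Let
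$\xi_i$ be the force \eqref{eq:modified} minus $E(t,X_i)$, and set
$\eta_t=\mu_t-f_t$ and
\begin{align*}
 \Xi(t)&=\frac1N\sum_iw_i(t)|\xi_i(t)|,\\
 \Theta(t)&=\theta_N+\frac1N\sum_i\Bigl(2-w_i(0)-w_i(t)+\int_0^t|\dot w_i|\dd u\Bigr)
 +\int_0^t\frac{\Xi(u)}{\sqrt{t-u}}\dd u.
\end{align*}
Let $\psi\in C_b^\infty$ and $\varphi_u=P_{u,t}^*\psi$. It\^o's formula for
$w_i\varphi_u(Z_i)$ gives
\begin{equation}\label{eq:split}
 \langle\eta_t,\psi\rangle=\cM_t(\psi)+\mathcal V_t(\psi),
\end{equation}
where
\begin{align*}
 \cM_t(\psi)&=\frac1N\sum_i\Bigl[\varphi_0(Z_i(0))-\langle\pi_i,\varphi_0\rangle
 +\sqrt{2\sigma}\int_0^tw_i\nabla_v\varphi_u(Z_i)\cdot\mathrm dB_i\Bigr],\\
 \mathcal V_t(\psi)&=\frac1N\sum_i\Bigl[\langle\pi_i-f_0,\varphi_0\rangle
 +\bigl[(1-w_i)\varphi_u(Z_i)\bigr]_{u=0}^{u=t}
 +\int_0^t(\dot w_i\varphi_u+w_i\xi_i\cdot\nabla_v\varphi_u)(Z_i)\dd u\Bigr].
\end{align*}
The initial terms in $\cM_t$ are martingale differences in $i$. By \eqref{eq:P}
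and the Burkholder--Davis--Gundy inequality,
\begin{equation}\label{eq:MV}
 |\mathcal V_t(\psi)|\le C\Theta(t)\|\psi\|_\infty,\qquad
 \|\cM_t(\psi)\|_{L^n(\Pp)}\le C_nN^{-1/2}\|\psi\|_{C^1}.
\end{equation}
The functional $\mathcal V_t$ is linear and defined pathwise, so the first bound
also applies to random $\psi$.

\subsection{Stability estimate}

\begin{proposition}\label{prop:stability}
Let $\Upsilon(t)=\Theta(t)+\|K^{>\delta}*\eta_t\|_\infty$. For
$\lambda\in[r_N,\ell]$, $H\le N$ and each fixed $n\ge1$, we have, up to a
negligible term,
\begin{equation}\label{eq:stab1}
 \sup_{t\le T}\|\ind_{\cA_H}\Upsilon(t)\|_{L^n(\Pp)}\lesssim
 \Pp(\cA_H)^{1/n}\Bigl(N^{-a_*}+N\lambda^{d-1}+\frac H{N\lambda}\Bigr).
\end{equation}
For $\lambda=0$,
\begin{equation}\label{eq:stab0}
 \sup_{t\le T}\E[\ind_{\cA_1}\Upsilon(t)]\lesssim N^{-a_*}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{The martingale part.} For $r>\ell$, regard $\cM^r(x)=\cM_t(K_r(x-\cdot))$ as
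an element of the Hilbert space with norm
$\|g\|_{(r)}^2=\sum_{j\le d}r^{2j}\|\nabla^jg\|_{L^2}^2$. Fix $z$. By \eqref{eq:P}
and Minkowski's inequality, the functions
\[
 x\mapsto P_{0,t}^*[K_r(x-\cdot)](z),\qquad x\mapsto\nabla_vP_{u,t}^*[K_r(x-\cdot)](z)
\]
have norms at most $Cr^{d/2-s-1}$ and $Cr^{d/2-s-1}\min\{(t-u)^{-1/2},1+1/r\}$,
respectively. The Burkholder--Davis--Gundy inequality in Hilbert space bounds the
$L^n(\Pp)$ norm of $\|\cM^r\|_{(r)}$ by $C_n(N^{-1}\log N)^{1/2}r^{d/2-s-1}$.
Sobolev's inequality on the dyadic cubes $Q$ of side $r$ gives
\begin{equation}\label{eq:sobolev}
 \sum_Qr^d\sup_Q|\cM^r|^2\le C\|\cM^r\|_{(r)}^2.
\end{equation}
Since $N^{-1/2}\max\{1,\ell^{d/2-s-1}\}\le CN^{-a_*}$, the variable
\[
 \mathcal G=\sum_{\ell<r\le\delta}\|\cM^r\|_{(r)}+\sum_{r>\delta}\|\cM^r\|_\infty
\]
has $L^n(\Pp)$ norm at most $C_nN^{-a_*}\log^2N$ for every $n$. We enlarge
$\mathcal N_t$ so that $\mathcal G\le N^{\eps-a_*}$ outside it. By
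\eqref{eq:split} and \eqref{eq:MV},
\begin{equation}\label{eq:far}
 \|K^{>\delta}*\eta_t\|_\infty\le\mathcal G+C\Theta(t).
\end{equation}
It therefore suffices to estimate $\Theta$.

\emph{Scales above $\ell$.} Since $\Pi$ is Lipschitz and fixes $K^{>\delta}*f_t$,
\begin{equation}\label{eq:xi}
 |\xi_i|\le\frac1N\sum_{j\ne i}|K^{\le\ell}(X_i-X_j)|+C\ell^\kappa
 +\sum_{\ell<r\le\delta}|K_r*\eta_t(X_i)|+C\|K^{>\delta}*\eta_t\|_\infty.
\end{equation}
We work on $\cA_H\setminus\mathcal N_t$. Apply the first bound in \eqref{eq:MV} to
$N^{-1}\sum_{i\notin\cB}n_i\cdot K_r(X_i-\cdot)$ with suitable unit vectors $n_i$,
and use Cauchy--Schwarz for $\cM^r$. With Lemma~\ref{lem:exceptional}(iii) and
\eqref{eq:sobolev}, this gives
\[
 \frac1N\sum_{i\notin\cB}|K_r*\eta_t(X_i)|
 \le Cr^{\kappa-d/q}\Theta(t)+Cr^{-d/(2q)}\|\cM^r\|_{(r)}.
\]
The coefficients $r^{\kappa-d/q}$ have a bounded sum.

For $i\in\cB$, the contributions of $f_t$ and of the particles outside $\cB$ to the
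sum over $r$ in \eqref{eq:xi} are at most $C$, again by
Lemma~\ref{lem:exceptional}(iii). Also
$\sum_{\ell<r\le\delta}|K_r|\le C(1+\phi_\delta)/\ell$. Hence
\[
 \frac1N\sum_{i\in\cB}\sum_{\ell<r\le\delta}|K_r*\eta_t(X_i)|
 \le C\frac{|\cB|+e_\cB}{N\ell}\lesssim\frac H{N\ell}.
\]
With $\Sigma=N^{-2}\sum_{i\ne j}w_i|K^{\le\ell}(X_i-X_j)|$, we conclude that
\begin{equation}\label{eq:Xi}
 \Xi(t)\le C\Theta(t)+\Sigma(t)+CN^{C_*\eps}\Bigl(N^{-a_*}+\frac H{N\ell}\Bigr)
 \quad\text{on }\cA_H\setminus\mathcal N_t.
\end{equation}
The coefficient of $\Theta$ is independent of $N$. On $\mathcal N_t$ we use the
trivial bound $\Xi\le\Sigma+CN$.

\emph{The case $\lambda=0$, $H=1$.} Proposition~\ref{prop:apriori} with $k=2$ gives
\[
 \E[\ind_{\cA_1}\Sigma]\le C\|K^{\le\ell}\|_{L^{q'}}\lesssim\ell^\kappa\le CN^{-a_*}.
\]
Moreover, $\theta_N$ and $1/(N\ell)$ are at most $N^{-a_*}$. Insert \eqref{eq:Xi}
into the definition of $\Theta$ and take expectations. Gronwall's inequality with
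kernel $(t-u)^{-1/2}$ gives \eqref{eq:stab0}.

\emph{The case $\lambda\ge r_N$.} Only pairs at distance between $\lambda$ and
$2\ell$ contribute to $\Sigma$. On $\cA_H\setminus\mathcal N_t$, the pairs inside
$\cB$ contribute at most $Ce_\cB/(N\lambda)\lesssim H/(N\lambda)$. Every particle
has at most $CN^{1/q}$ neighbors outside $\cB$ within distance $2\ell$. By
Lemma~\ref{lem:exceptional}(ii), the number of the remaining pairs within distance
$r\le2\ell$ is therefore $\lesssim N^2r^d+H$. Since $\lambda^{-s}\le N$,
\[
 \Sigma\lesssim\frac H{N\lambda}
 +\sum_{\lambda\le r\le2\ell}\Bigl(r^\kappa+\frac H{N^2r^{s+1}}\Bigr)
 \lesssim\ell^\kappa+\frac H{N\lambda}.
\]
Next let $I=\{i:d_i\le2\lambda\}$. Outside $I$ we have $w_i=1$ and $\dot w_i=0$.
For $i\in I$ and almost every time, $|\dot w_i|\le(|V_i|+|V_j|)/\lambda$ for a
nearest neighbor $j$ of $i$, and $j\in I$. A point is a nearest neighbor of a
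bounded number of others. Thus Lemma~\ref{lem:exceptional}(i) and (ii) give
\[
 \frac1N\sum_i(1-w_i+|\dot w_i|)\le C\frac{|I|+e_I}{N\lambda}
 \lesssim N\lambda^{d-1}+\frac H{N\lambda}.
\]
On all of $\cA_H$, the moments of these quantities are bounded by powers of $N$:
we have $\Sigma\le Cr_N^{-s-1}$, and $e_I\le e_N$ obeys the tail bound in the proof
of Lemma~\ref{lem:exceptional}(i). The events $\mathcal N_u$ therefore contribute
negligibly. Minkowski's and Gronwall's inequalities give \eqref{eq:stab1}.
\end{proof}

\subsection{Return to the original dynamics}

Let $\mathcal C=\{\sup_{t\le T}\|K^{>\delta}*\eta_t\|_\infty\ge1\}$. Until this
norm reaches one, the force \eqref{eq:modified} is the force in \eqref{eq:sde}. By
pathwise uniqueness, the two systems coincide on $[0,T]$ outside $\mathcal C$.

\begin{lemma}\label{lem:unclip}
For $H\le N$ and each fixed $n$, we have
$\Pp(\cA_H\cap\mathcal C)\le C_n\sup_t\E[\ind_{\cA_H}\Upsilon(t)^n]$ up to a
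negligible term.
\end{lemma}

\begin{proof}
Proposition~\ref{prop:apriori} with $k=N$ and Jensen's inequality in time give
\[
 \E\Bigl[\ind_{\cA_H}\exp\Bigl(c\int_0^T\sum_i|V_i|^2\dd t\Bigr)\Bigr]\le C^N.
\]
Hence $N^{-1}\int_0^T\sum_i|V_i|^2\le C$ on $\cA_H$ outside a negligible event. In
that case $\|K^{>\delta}*(\mu_t-\mu_u)\|_\infty\le C|t-u|^{1/2}$. The map
$t\mapsto K^{>\delta}*f_t$ is uniformly continuous in $L^\infty$. Thus
$\mathcal C$ forces $\Upsilon(t)\ge1/2$ at some point of a finite time grid that
does not depend on $N$. Markov's inequality concludes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
Take the product initial law, and let $F_k^H$ be the marginals of \eqref{eq:sde}
restricted to $\cA_H$. For $\Psi\in C_c^\infty$ with $|\Psi|\le1$, apply It\^o's
formula to
\[
 w_1\cdots w_k\,\bigl[(P_{u,t}^*)^{\otimes k}\Psi\bigr](Z_1,\dots,Z_k).
\]
Each velocity gradient is at most $C(t-u)^{-1/2}$, because the other $k-1$ factors
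are Markov operators. Since $\cA_H$ is a symmetric initial event, we obtain
\begin{equation}\label{eq:layerTV}
 \|F_k^H(t)-P_{0,t}^{\otimes k}F_k^H(0)\|_1
 \le Ck\,\E[\ind_{\cA_H}\Theta(t)]+2\Pp(\cA_H\cap\mathcal C).
\end{equation}
For $2\le H\le N$, use \eqref{eq:stab1} and Lemma~\ref{lem:unclip} with $n=1$ and
$\lambda=r_N$. Note that $Nr_N^{d-1}=\theta_N/r_N=N^{-\kappa/s}$. The event
$\cA^c$ and the layers $H>N$ have total probability at most $C(N^{-p}+\theta_N)$.
Summing with \eqref{eq:layers} gives
\begin{equation}\label{eq:badlayers}
 \bigl\|F_{N,k}(t)-f_t^{\otimes k}-\bigl(F_k^1(t)-P_{0,t}^{\otimes k}F_k^1(0)\bigr)\bigr\|_1
 \lesssim k\bigl(N^{-a_*-(d/s-2)_+}+\Delta_N\bigr).
\end{equation}
For $H=1$, take $\lambda=0$. By \eqref{eq:stab0} and Lemma~\ref{lem:unclip}, the
right-hand side of \eqref{eq:layerTV} is $\lesssim kN^{-a_*}$. Since $b_*>a_*$ and
$\eps$ is arbitrary, the theorem follows.
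\end{proof}

\section{Proof of the sharp estimate}\label{sec:sharp}

In this section $d\ge3$, the initial law is $Q_N^0$, and $k$ stays bounded
independently of $N$. Thus $\cA_1=\cA$. We write $G_k=G_k^1$ and $G_0=\Pp(\cA)$.

Take $\lambda=\max\{r_N,N^{-2/d}\}$ in \eqref{eq:stab1}. Then $N\lambda^{d-1}$ and
$1/(N\lambda)$ are at most $N^{-\kappa/s}+N^{-1/3}$. Put
$\gamma=\frac12\min\{1/3,\kappa/d\}$. For small $\eps$, \eqref{eq:MV} and
Lemma~\ref{lem:unclip} give
\begin{equation}\label{eq:conc}
 \|\ind_\cA\langle\eta_t,\psi\rangle\|_{L^n(\Pp)}\le C_nN^{-\gamma}\|\psi\|_{C^1}
 \quad\text{for all }n,\qquad \cA\cap\mathcal C\ \text{is negligible}.
\end{equation}
Let $m_t=\bar S_t\mathfrak m_{\beta(T)/2}$, and write $\|\cdot\|_{p,m}$ for the
norm with weight $m_t^{\otimes k}$. By \eqref{eq:P}, \eqref{eq:mbeta} and
Proposition~\ref{prop:apriori},
\begin{equation}\label{eq:Gm}
 f_t\le Cm_t,\qquad \|G_k(t)\|_{q,m}\le C_k.
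\end{equation}

\subsection{The hierarchy of correlation errors}

A subscript $I\subset[k]=\{1,\dots,k\}$ indicates the variables of a function.
Define
\[
 \cE_k=\sum_{I\subset[k]}(-1)^{k-|I|}G_I\,f^{\otimes([k]\setminus I)}
 =\E\Bigl[\ind_\cA\bigotimes_{i\le k}(\delta_{Z_i}-f)\Bigr].
\]
Relative to the linear equation with field $E$, the flux of $G_I$ in the variable
$v_i$, $i\in I$, is
\[
 \frac1N\sum_{l\in I\setminus\{i\}}K(x_i-x_l)G_I
 +\int K(x_i-x_*)\Bigl[\Bigl(1-\frac{|I|}N\Bigr)G_{I\cup\{*\}}-G_If(z_*)\Bigr]\dd z_*
 +\zeta_{i,I}.
\]
The last term is due to $\Pi$. It satisfies $|\zeta_{i,I}|\le CG_I$ and
$\|\zeta_{i,I}\|_1\le C\Pp(\cA\cap\mathcal C)$. Writing
$\delta_{Z_i}=(\delta_{Z_i}-f)+f$ shows that
\[
 \sum_{I\ni i}(-1)^{k-|I|}\bigl[G_{I\cup\{*\}}-G_If(z_*)\bigr]f^{\otimes([k]\setminus I)}
 =\cE_{k+1}+f(z_i)\,\cE_k^{i\to*},
\]
where $i\to*$ means that $z_i$ is replaced by $z_*$. Let
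$K^\sharp=\sum_{r>r_N}K_r$. For a family $h=(h_k)$, define
\[
 \Phi_i[h]=E(t,x_i)h_k+\int K^\sharp(x_i-x_*)\bigl[h_{k+1}+f(z_i)h_k^{i\to*}\bigr]\dd z_*.
\]
Duhamel's formula now gives $\cE_k=\Gamma_k+D_k$, with $D_k(0)=\cE_k(0)$ and
\begin{align}
 \Gamma_k(t)&=-\frac1N\sum_{j\ne l}\int_0^tS_{t-u}\nabla_{v_j}\cdot g_{jl}(u)\dd u,
 \label{eq:Gamma}\\
 D_k(t)&=S_{t-t_0}D_k(t_0)-\sum_i\int_{t_0}^tS_{t-u}\nabla_{v_i}\cdot
 \bigl(\Phi_i[D]+\Phi_i[\Gamma]+\mathcal R_i\bigr)(u)\dd u\label{eq:D}
\end{align}
for $0\le t_0\le t$. Here
\[
 g_{jl}=K(x_j-x_l)\sum_{I\ni j,l}(-1)^{k-|I|}G_If^{\otimes([k]\setminus I)},
\]
and $\mathcal R_i$ collects the terms containing $|I|/N$, $\zeta_{i,I}$ or
$K-K^\sharp$. With $\bar K_{jl}=\bar K(x_j-x_l)$, we have
\begin{equation}\label{eq:sources}
 \|g_{jl}\|_{p,\bar K_{jl}m^{\otimes k}}\le C_k,\qquad
 \|\mathcal R_i\|_{p,m}\le C_kN^\eps\Delta_N.
\end{equation}
The first bound follows from \eqref{eq:Gm} and H\"older's inequality, since
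$\bar K$ is locally in $L^{(q/p)'}$ by \eqref{eq:pq}. In the second, H\"older's
inequality bounds the terms with $|I|/N$ by $C_k/N$, and those with $K-K^\sharp$ by
$C_k\|K-K^\sharp\|_{L^{p'}}\le C_kr_N^{\kappa-d/p}$. The terms with $\zeta_{i,I}$
are negligible, by interpolation between \eqref{eq:conc} and \eqref{eq:Gm}.

\subsection{Weights with one correlated pair}

Set $\Lambda_r(\tau)=r^\kappa(r+\tau)^{-s-1}$ for $r\le1$, and
$\Lambda_r(\tau)=r^{-s-1}$ for $r>1$.

\begin{lemma}\label{lem:loop}
For $u+\tau\le T$ and every $y\in\mathcal D$,
\[
 r^{-s-1}\int\ind_{\{|y-x_2|\le Cr\}}\,\bar S_\tau(\bar K_{12}m_u^{\otimes2})(z_1,z_2)\dd z_2
 \le C\Lambda_r(\tau)\,m_{u+\tau}(z_1).
\]
\end{lemma}

\begin{proof}
Condition on the Gaussian displacement of the second particle. Since
$\bar S_\tau m_u=m_{u+\tau}$, it suffices to bound
\[
 J=\iint\ind_{\{|y'-x-\tau v|\le Cr\}}\bar K(x'-x)m_u(x,v)\dd x\dd v
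\]
by $Cr^{s+1}\Lambda_r(\tau)$, uniformly in $x',y'$. We always have $J\le C$, which
settles $r>1$. For $r\le1$, use $m_u\le Ce^{-c|v|^2}$. Integration in $x$ first
gives $J\le Cr^\kappa$. Alternatively, take $x+\tau v$ as a new variable and
integrate in $v$ first. This gives
\[
 J\le Cr^d\sup_x\int\bar K(x+\tau v)e^{-c|v|^2}\dd v\le Cr^d\tau^{-s-1}.\qedhere
\]
\end{proof}

Define
\[
 L_r=\frac1N\int_0^T\Lambda_r(\tau)\Bigl(\log(2+1/\tau)+\frac\tau r\Bigr)\dd\tau.
\]
Direct integration gives $L_r\le CN^{-1}r^{-s-1}$ for $r>1$, and
\begin{equation}\label{eq:Lr}
 L_r\le CN^{-1}r^{\kappa-\max\{s,1\}}\log(2/r)\quad(r\le1),\qquad
 \sum_{r>r_N}L_r\le C\Delta_N\log^2N.
\end{equation}
For the sum we used $N^{-1}r_N^{\kappa-s}=N^{-\kappa/s}$ when $s\ge1$, and
$\kappa\ge1$ when $s<1$. The latter holds because $d\ge3$.

The weights for $D_k$ are
\begin{align*}
 \omega_t&=\frac{r_N}N\bar S_t(\bar K_{12}m_0^{\otimes2})
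 +\frac1N\int_0^t\bar S_{t-u}(\bar K_{12}m_u^{\otimes2})\dd u,\\
 W_k(t)&=N^{2\eps}\Delta_Nm_t^{\otimes k}+\sum_{j<l}\omega_t(z_j,z_l)\prod_{i\ne j,l}m_t(z_i).
\end{align*}
They satisfy
\begin{equation}\label{eq:W}
 \bar S_{t-u}W_k(u)\le W_k(t),\qquad \|W_k\|_1\le C_kN^{2\eps}\Delta_N,\qquad
 \|g\|_{p,W_k}\le\Delta_N^{-1}\|g\|_{p,m}.
\end{equation}
By \eqref{eq:schur}, $\bar S_{t-u}$ is a contraction between the corresponding
weighted spaces. For $r>r_N$ we have $r_N\Lambda_r(t)\le C\int_0^T\Lambda_r$, so
Lemma~\ref{lem:loop} yields
\begin{equation}\label{eq:omega}
 \int|K_r(y-x_2)|\,\omega_t(z_1,z_2)\dd z_2\le CL_r\,m_t(z_1).
\end{equation}

\begin{lemma}\label{lem:Phi}
We have
$\|\Phi_i[h]\|_{p,W_k}\le C_k(\|h_k\|_{p,W_k}+\|h_{k+1}\|_{p,W_{k+1}})$.
\end{lemma}

\begin{proof}
Observe that $W_{k+1}=W_k\,m(z_*)+\sum_j\omega(z_j,z_*)\prod_{l\ne j}m(z_l)$, and
that $|K^\sharp|^{p'-1}\le CN^\eps$ by \eqref{eq:pq}. Hence \eqref{eq:Lr} and
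\eqref{eq:omega} give
\[
 \int|K^\sharp(x_i-x_*)|^{p'}W_{k+1}\dd z_*
 \le CW_k+C_kN^\eps\Delta_N\log^2N\,m^{\otimes k}\le C_kW_k.
\]
H\"older's inequality in $z_*$ bounds the term with $h_{k+1}$. The same bound
applies to $f(z_i)h_k^{i\to*}$, because $f\le Cm$ and
$W_{k+1}\ge m(z_i)W_k^{i\to*}$. Finally, $E$ is bounded.
\end{proof}

\subsection{Estimate of the pair contribution}

\begin{lemma}\label{lem:pair}
For $0\le t_0\le t\le T$,
\[
 \Bigl\|\int_{t_0}^tS_{t-u}\nabla_{v_i}\cdot\Phi_i[\Gamma](u)\dd u\Bigr\|_{p,W_k(t)}
 \le C_kN^\eps.
\]
\end{lemma}

\begin{proof}
Insert \eqref{eq:Gamma}. We obtain finitely many terms. Each is $N^{-1}$ times an
integral over $u'<u$ of an operator applied to one function $g=g_{jl}(u')$ of
$k'\in\{k,k+1\}$ variables. Put $\tau=u-u'$ and $\tau'=t-u$.

We dominate each term by $\mathsf T|g|$, where $\mathsf T$ is a positive operator
acting on functions of time and of these $k'$ variables. From the bounds below, the
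$L^1$ operator norm of $\mathsf T$ is at most $C_kr_N^{-s-2}\le C_kN^{p\eps}$. By
\eqref{eq:schur} and \eqref{eq:sources}, it then suffices to show that
\begin{equation}\label{eq:Tbound}
 \mathsf T(\bar K_{jl}m^{\otimes k'})\le C_kW_k(t).
\end{equation}

\emph{Neither $z_j$ nor $z_l$ is integrated out.} This case includes the term with
$E$. Bound both velocity derivatives by \eqref{eq:gauss}. We have $f\le Cm$,
\[
 \int\bar K(x_i-x_*)m_u(z_*)\dd z_*\le C,\qquad\int_{u'}^t(\tau\tau')^{-1/2}\dd u=\pi.
\]
The left-hand side of \eqref{eq:Tbound} is thus at most
$C_k\,\omega_t(z_j,z_l)\prod_{n\ne j,l}m_t(z_n)$.

\emph{The integrated variable $z_*$ is $z_j$ or $z_l$.} Consider one piece $K_r$ of
$K^\sharp$. We claim that the two derivatives together cost at most a constant times
\[
 c_r(\tau,\tau')=\frac1{\sqrt{\tau'}}\Bigl(\frac1{\sqrt{\tau+\tau'}}+\frac\tau r\Bigr),
\]
when $S$ is replaced by $\bar S$ and $K_r$ by $r^{-s-1}\ind_{\{|x|\le Cr\}}$. For
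$\tau>\tau'$ this follows from \eqref{eq:gauss}.

For $\tau\le\tau'$, let $\mathsf D=\nabla_{v_j}+\tau\nabla_{x_j}$. By
\eqref{eq:comm}, each component of $K_r$ satisfies
\[
 K_r(x_i-x_*)\,S_\tau\nabla_{v_j}\cdot g
 =\mathsf D\cdot\bigl[K_r(x_i-x_*)S_\tau g\bigr]
 -\tau\nabla_{x_j}\bigl[K_r(x_i-x_*)\bigr]\cdot S_\tau g.
\]
Together with the outer derivative, the last term costs $\tau/(r\sqrt{\tau'})$. If
$j=*$, the first term vanishes after integration in $z_*$. Otherwise $\mathsf D$
commutes with that integration. It also commutes with the factor $f(z_i)$ when this
factor is present, since then $j\ne i$. By \eqref{eq:gauss}, the operator
$S_{\tau'}\nabla_{v_i}\mathsf D$ costs $1/\tau'+\tau/\tau'^2\le2/\tau'$. This
proves the claim.

Finally, $\int_0^Tc_r\dd\tau'\le C(\log(2+1/\tau)+\tau/r)$. By Lemma~\ref{lem:loop}
and \eqref{eq:Lr}, the left-hand side of \eqref{eq:Tbound} is at most
$C_k\sum_{r>r_N}L_r\,m_t^{\otimes k}\le C_kW_k(t)$.
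\end{proof}

\subsection{Closure and iteration of the hierarchy}

Let $\tau_0=N^{-2\eps}$, and assume that $\eps\le\gamma/(8d+8)$.

\begin{lemma}\label{lem:closure}
There is $k_0$, independent of $N$, such that
$\|S_{\tau_0}D_k(t-\tau_0)\|_{p,W_k(t)}\le C_kN^\eps$ for $k\ge k_0$ and
$\tau_0\le t\le T$.
\end{lemma}

\begin{proof}
Put $t_0=t-\tau_0$. By \eqref{eq:gauss},
\[
 |S_{\tau_0}\Gamma_k(t_0)|\le C_k\tau_0^{-1/2}\frac1N\sum_{j\ne l}
 \int_0^{t_0}\bar S_{t-u}|g_{jl}(u)|\dd u.
\]
Its norm is at most $C_kN^\eps$ by \eqref{eq:schur} and \eqref{eq:sources}. It
remains to treat $g=S_{\tau_0}\cE_k(t_0)$.

Fix $z_1,\dots,z_k$. Let $\psi_i$ be the kernel $\mathsf k_{\tau_0}$ with final
point $z_i$, minus its $f_{t_0}$-average. Then
$\|\psi_i\|_{C^1}\le C\tau_0^{-2d-2}\le CN^{\gamma/2}$. By exchangeability,
\[
 g(z_1,\dots,z_k)=\frac{(N-k)!}{N!}\,\E\Bigl[\ind_\cA
 \sum_{j_1,\dots,j_k\text{ distinct}}\ \prod_i\psi_i(Z_{j_i}(t_0))\Bigr].
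\]
By inclusion--exclusion, $N^{-k}$ times the sum is a linear combination, over the
partitions of $[k]$ into blocks $J$, of the products
\[
 \prod_JN^{1-|J|}\Bigl\langle\mu_{t_0},\prod_{i\in J}\psi_i\Bigr\rangle.
\]
A singleton contributes $\langle\eta_{t_0},\psi_i\rangle$, which is controlled by
\eqref{eq:conc}. For a larger block, $N^{1-|J|}\le N^{-\gamma|J|}$. H\"older's
inequality gives $\|g\|_\infty\le C_kN^{-\gamma k/2}$.

Choose $\vartheta\in(0,1/2)$ with $(1-2\vartheta)\nu>d$. By Cauchy--Schwarz,
\eqref{eq:mbeta} and \eqref{eq:Gm},
\[
 \|g\|_{p,m}^p\le\|g\|_\infty^\vartheta\,\|g\|_{2p-2\vartheta,m}^{p-\vartheta}
 \Bigl(\int m_t^{1-2\vartheta}\Bigr)^{k/2}\le C_kN^{-\gamma\vartheta k/2}.
\]
For $k\ge2p/(\gamma\vartheta)$, \eqref{eq:W} gives $\|g\|_{p,W_k}\le C_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
Let $Y_k=\sup_{t\le T}\|D_k(t)\|_{p,W_k(t)}$. By \eqref{eq:Gm} and H\"older's
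inequality, $\|\Phi_i[\cE]\|_{p,m}\le C_k$. Hence \eqref{eq:D} gives
$\|D_k\|_{p,m}\le C_k$, and so $Y_k\le C_kN$.

At time zero, $0\le Q_{N,k}^0-G_k(0)\le C_km_0^{\otimes k}$. This difference has
mass at most $CN^{-p}$, so its $\|\cdot\|_{p,m}$ norm is at most $C_k/N$. Since
$\ind_{\{|x|\le r_N\}}\le(r_N/N)\bar K(x)$, \eqref{eq:Q0} yields
$\|D_k(0)\|_{p,W_k(0)}\le C_k$.

We now estimate \eqref{eq:D} by \eqref{eq:gauss}, \eqref{eq:sources} and
Lemmas~\ref{lem:Phi} and~\ref{lem:pair}. With $t_0=0$, Gronwall's inequality gives
\begin{equation}\label{eq:long}
 Y_k\le C_k(Y_{k+1}+N^\eps),\qquad k\ge1.
\end{equation}
With $t_0=(t-\tau_0)_+$, Lemma~\ref{lem:closure} gives
\begin{equation}\label{eq:short}
 Y_k\le C_kN^{-\eps}(Y_k+Y_{k+1})+C_kN^\eps,\qquad k\ge k_0.
\end{equation}
In \eqref{eq:short}, absorb $Y_k$ on the left, iterate $\lceil1/\eps\rceil$ times,
and use the bound $C_kN$ at the last level. We obtain
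\begin{equation}\label{eq:Y}
 Y_k\le C_kN^\eps
\end{equation}
for $k\ge k_0$. By \eqref{eq:long}, it holds for every $k\ge1$.

Since $\|\Gamma_k\|_1\le C_k/N$ and $\|D_k\|_1\le Y_k\|W_k\|_1^{1/p'}$, it follows
that $\|\cE_k\|_1\le C_kN^{4\eps}\Delta_N$. Finally,
$G_k=\sum_{I\subset[k]}\cE_If^{\otimes([k]\setminus I)}$ with
$\cE_\emptyset=\Pp(\cA)$, and
$\|Q_{N,k}-G_k\|_1\le\Pp(\cA^c)+2\Pp(\cA\cap\mathcal C)\le CN^{-p}$. As $\eps$ is
arbitrarily small, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
The measure $\ind_{\cA_1}f_0^{\otimes N}$ is within $CN^{-p}$ of
$\mathcal Z_NQ_N^0$, and $\mathcal Z_N\le1$. Therefore
\[
 \|F_k^1(t)-P_{0,t}^{\otimes k}F_k^1(0)\|_1
 \le\|Q_{N,k}(t)-f_t^{\otimes k}\|_1+\|Q_{N,k}^0-f_0^{\otimes k}\|_1+CN^{-p}.
\]
Combine this with Theorem~\ref{thm:sep} and \eqref{eq:badlayers}.
\end{proof}

\section{Lower bounds}\label{sec:lower}

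If $s<d/2$, then $\mathcal Z_N\ge1-CN\theta_N\to1$. The two initial laws are then
asymptotically equal in total variation, and $F_{N,1}\ge\frac12Q_{N,1}$ for large
$N$. The first fact transfers the proof of (i) to $Q_N^0$, and the second transfers
the proof of (ii) to $f_0^{\otimes N}$.

\subsection{Conservation of momentum}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(i)]
Here $V_i$ refers to \eqref{eq:sde}. Suppose that
$\|F_{N,2}(t)-f_t^{\otimes2}\|_1=o(1/(N\log N))$ along a subsequence. Since $K$ is
odd, $\bar v=\int vf_t=\int vf_0$. By \eqref{eq:P} and \eqref{eq:mbeta}, there is
$A$ such that $\int_{|v|^2>A\log N}(1+|v|^2)f_t\le N^{-2}$. Set
\[
 J_N=N^{-1/2}\sum_i(V_i(t)-\bar v)\ind_{\{|V_i(t)|^2\le A\log N\}}.
\]
Expanding the square gives $\E|J_N|^2\to\int|v-\bar v|^2f_t$ along the subsequence.
By a union bound, all the indicators equal one with probability tending to one. On
that event the forces cancel, and
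\[
 J_N=N^{-1/2}\sum_i\bigl(V_i(0)-\bar v+\sqrt{2\sigma}B_i(t)\bigr).
\]
The central limit theorem and Fatou's lemma give
$\int|v-\bar v|^2f_t\ge\int|v-\bar v|^2f_0+2d\sigma t$, a contradiction.
\end{proof}

\subsection{Hard collisions}

Assume the hypotheses of Theorem~\ref{thm:lower}(ii), and keep the notation of
Section~\ref{sec:sharp}. Thus $s>\max\{1,\kappa\}$ and
$\Delta_N=r_N^\kappa=Nr_N^{d-1}$. Fix a small $\alpha\in(0,1/s)$ and set
$t=N^{-\alpha}$. Let $\mathbf e_1,\mathbf e_2$ be orthonormal vectors, and put
$v^*=0.9(\mathbf e_1+\mathbf e_2)$, so that $|v^*|>1.27$. Let $U$ be the density of
two isolated particles, with $\mathcal P_2U=0$ and $U(0)=G_2(0)$.

\begin{lemma}\label{lem:two}
We have $\int\ind_{\{|v_1-v^*|\le1/20\}}U(t)\ge c\,t\,r_N^{d-1}$.
\end{lemma}

\begin{proof}
Since $tr_N^{d-1}\ge N^{-3}$ and $p\ge4$, we may replace $U(0)$ by $Q_{N,2}^0$. Use
the variable $y=(x_1-x_2)/r_N$ and the time unit $r_N$. The rescaled force is
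bounded by $C|y|^{-s-1}$, and the rescaled noise tends to zero. The limiting system
is
\[
 \dot y=v_1-v_2,\qquad\dot v_1=-\dot v_2=c_ss\,y|y|^{-s-2}.
\]
Its deflection angle varies continuously from $\pi$ to $0$ with the impact
parameter. Hence it has an orbit with incoming velocities
$(0.9\mathbf e_1,0.9\mathbf e_2)$ and outgoing velocities $(v^*,0)$, corresponding
to the angle $\pi/2$. Let $\mathcal O$ be the set where $x_1$ lies in a small fixed
ball about $0$ and $(y,v_1,v_2)$ lies in a small fixed ball about a point of this
orbit. Then $|\mathcal O|\ge cr_N^d$.

There is a constant $A$ with the following property, if the second ball is small
enough. From any point of $\mathcal O$, with probability at least $1/2$, throughout
$[Ar_N,t]$ the path lies outside $\mathcal O$, satisfies $|y|>1$, and has velocities
within $1/20$ of the outgoing ones. Indeed, by continuous dependence the path
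follows the orbit up to the rescaled time $A$. From then on, $|y|$ grows linearly as
long as the velocities remain in these balls. The remaining impulse is
$O(A^{-s})$, and the Brownian increments on $[0,t]$ tend to zero, so the velocities
do remain there.

The same holds for the diffusion with reversed drift and the incoming velocities.
The drift is divergence free, so $U(u,\cdot)$ is the expectation of $U(0)$ along
this reversed diffusion. By \eqref{eq:Q0} and the hypothesis on $f_0$, we get
$U(u)\ge c$ on $\mathcal O$ for $u\in[t/4,t/2]$.

Call $u\in[t/4,t/2]$ good if the path is in $\mathcal O$ at time $u$ and behaves as
above on $[u+Ar_N,t]$. By the Markov property, the expected measure of the good
times is at least $ctr_N^d$. Two good times differ by at most $Ar_N$. A good time
therefore exists with probability at least $ctr_N^{d-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(ii)]
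Let $O=\{|v-v^*|\le1/5\}$, which is at positive distance from the unit ball. Since
$t=N^{-\alpha}$, the function $\bar S_uf_0$ has negligible mass on $\{v\in O\}$ for
$u\le t$, and so does $f_u$. We show that
\begin{equation}\label{eq:varrho}
 \varrho:=\sup_{u\le t}\int\ind_O(v)G_1(u)\ge c\,t\Delta_N.
\end{equation}
Since $\cA\cap\mathcal C$ is negligible and $\alpha$ is arbitrarily small, this
proves the theorem. Negligible terms are omitted below.

Choose smooth functions $\psi,\widetilde\chi$ of $v$ with
\[
 \ind_{\{|v-v^*|\le1/20\}}\le\psi\le\ind_{\{|v-v^*|\le1/10\}},\qquad
 \ind_{\{|v-v^*|\le3/20\}}\le\widetilde\chi\le\ind_O.
\]
Set $\psi_u=\widetilde\chi\,e^{\sigma(t-u)\Delta}\psi$. This function has bounded
derivatives, and $(\partial_u+\sigma\Delta)\psi_u$ is uniformly negligible. For a
kernel $K'$ and a two-particle function $g$, write
\[
 \mathcal I[K',g]=\int_0^t\!\!\int K'(x_1-x_2)\cdot\nabla\psi_u(v_1)\,g(u)\dd z_1\dd z_2\dd u.
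\]
It\^o's formula for $\psi_u(V_1)$ in the two systems, and Lemma~\ref{lem:two}, give
\begin{equation}\label{eq:two-I}
 |\mathcal I[K,G_2]|\le2\varrho,\qquad
 \mathcal I[K^{\le\delta},U]=N\int\psi(v_1)U(t)\ge c\,t\Delta_N.
\end{equation}
We compare these quantities scale by scale. Let $r_-$ and $r_+$ be dyadic numbers
comparable to $r_Nt^{-1/(4\kappa)}$ and $t^{1/(s+1)}$. For small $\alpha$ we have
$r_N<r_-<r_+<\delta$.

\emph{Scales below $r_-$.} The fluxes of $G_2$ in the proof of
Proposition~\ref{prop:apriori} are bounded in $\|\cdot\|_{q,M_2}$. Applying
\eqref{eq:energy} to $G_2-U$ gives $\|G_2-U\|_{q,M_2}\le Ct^{1/2}$ on $[0,t]$. Hence
\[
 |\mathcal I[K^{\le r_-},G_2-U]|\lesssim t^{3/2}r_-^\kappa\le Ct^{5/4}\Delta_N.
\]

\emph{Scales above $r_+$.} We have
$|\mathcal I[K^{>r_+},G_2]|\le Ctr_+^{-s-1}\varrho\le C\varrho$.

\emph{The remaining scales.} These are $r_-<r\le r_+$ for $G_2$, and
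$r_-<r\le\delta$ for $U$. Write
\[
 G_2=D_2+\Gamma_2+G_1\otimes f+f\otimes(G_1-G_0f),\qquad U(u)=S_uU(0)+\Gamma^U(u).
\]
Here $\Gamma^U$ is given by \eqref{eq:Gamma} with $g_{jl}=K^{\le\delta}(x_j-x_l)U$,
which satisfies the first bound in \eqref{eq:sources}. The terms
$f\otimes(G_1-G_0f)$ and $S_uU(0)$ contribute negligibly, and $G_1\otimes f$
contributes at most $C\varrho$.

For $\Gamma_2$ and $\Gamma^U$, use \eqref{eq:comm} and move
$\nabla_{v_j}+\tau\nabla_{x_j}$ onto $K_r\cdot\nabla\psi_u$, at the cost
$C(1+\tau/r)$. By Lemma~\ref{lem:loop}, \eqref{eq:Lr} and \eqref{eq:schur}, their
contribution is $\lesssim tN^{-1}r_-^{\kappa-s}$. For $D_2$, we use \eqref{eq:Y},
\eqref{eq:omega} and \eqref{eq:schur}, and obtain a contribution
$\lesssim t(\Delta_Nr_+^\kappa+N^{-1}r_-^{\kappa-s})$.

Since $N^{-1}r_-^{\kappa-s}\le C\Delta_Nt^{(s-\kappa)/(4\kappa)}$, these bounds and
\eqref{eq:two-I} yield
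\[
 c\,t\Delta_N\le C\varrho+CN^{C_*\eps}t^{1+c_3}\Delta_N,\qquad
 c_3=\min\Bigl\{\frac14,\frac\kappa{s+1},\frac{s-\kappa}{4\kappa}\Bigr\}>0.
\]
Choosing $\eps$ with $C_*\eps<\alpha c_3$ proves \eqref{eq:varrho}.
\end{proof}

\appendix
\section{Approximation at fixed particle number}\label{app}

\paragraph{The modified dynamics.} The second term in \eqref{eq:modified} is smooth,
bounded and independent of the velocities. The drift of $e_N$ in It\^o's formula is
therefore at most $C_N(1+e_N)$. Stopping on the level sets of $e_N$, as in
\cite[Proposition~4.2]{JW1}, gives global existence and shows that the minimal
distance between particles on $[0,T]$ is almost surely positive.

Replace $\phi_\delta$ by $\upsilon_n(\phi_\delta)$, where $\upsilon_n$ is smooth,
$0\le\upsilon_n(y)\le y$, $\upsilon_n(y)=y$ for $y\le n$, and $\upsilon_n$ is
constant for $y\ge2n$. The regularized and singular paths coincide on $[0,T]$ with
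probability tending to one as $n\to\infty$. Their laws thus converge in total
variation.

\paragraph{The weighted estimate.} Define $M_k^n\ge M_k$ with the regularized
potential. The initial bound in the proof of Proposition~\ref{prop:apriori} remains
valid. If $0\le\upsilon_n'\le1$, as we may assume, all its constants are independent
of $n$.

At fixed $N,n$, approximate the initial density in $\|\cdot\|_{q,M_N^n}$ by
nonnegative symmetric functions in $C_c^\infty$. The marginals then converge in their
own weighted norms and in $L^1$. The resulting solutions are smooth. Since the
additional drift is bounded and divergence free, $e^{CNt}M_N^n$ is a supersolution.
Hence $h$ and $\mathcal F_i/M_k^n$ are bounded. Because $M_k^n$ is integrable against
polynomials in the velocities, a phase-space cutoff can be inserted and removed in
the derivation of \eqref{eq:energy}. The final bounds for $G_k^H$ and $G_2-U$ pass to
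the limit by $L^1$ convergence and Fatou's lemma.

The Duhamel formulas in Sections~\ref{sec:sharp} and~\ref{sec:lower} follow from
It\^o's formula for $S_{t-u}^*\Psi$. All the fluxes are integrable by the weighted
bounds.

\paragraph{The propagator $P$.} The first bound in \eqref{eq:P} uses only that $E$ is
bounded. It implies that $E=\sum_rK_r*\rho_f$ converges uniformly, so $E$ is uniformly
continuous and its mollifications converge uniformly. For $\psi\in C_b^\infty$, the
series defining $P$ shows that the corresponding functions $P_{u,t}^*\psi$ and their
velocity gradients converge uniformly. The It\^o formulas of Section~\ref{sec:full}
involve only these quantities, and so they pass to the limit from smooth fields.

\begin{thebibliography}{99}\small
\bibitem{BDM} A. Bernou, M. Duerinckx, M. M\'enard, \emph{Creation of chaos for
interacting Brownian particles}, arXiv:2504.09917.
\bibitem{Bo} F. Bouchut, \emph{Existence and uniqueness of a global smooth solution
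for the Vlasov--Poisson--Fokker--Planck system in three dimensions}, J. Funct. Anal.
111 (1993), 239--258.
\bibitem{BDJ} D. Bresch, M. Duerinckx, P.-E. Jabin, \emph{A duality method for
mean-field limits with singular interactions}, arXiv:2402.04695.
\bibitem{BJS} D. Bresch, P.-E. Jabin, J. Soler, \emph{A new approach to the
mean-field limit of Vlasov--Fokker--Planck equations}, Anal. PDE 18 (2025).
\bibitem{Du} M. Duerinckx, \emph{On the size of chaos via Glauber calculus in the
classical mean-field dynamics}, arXiv:1912.01366.
\bibitem{DJ1} M. Duerinckx, P.-E. Jabin, \emph{Correlation estimates for Brownian
particles with singular interactions}, arXiv:2510.01507.
\bibitem{DJ2} M. Duerinckx, P.-E. Jabin, \emph{A duality method for mean-field limits
with singular interactions: the 2D Vlasov--Poisson equation and fluctuations},
arXiv:2608.04104.
\bibitem{FW} X. Feng, Z. Wang, \emph{Modulated Gibbs measure and mean-field limit for
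3D Vlasov--Poisson--Fokker--Planck equations}, arXiv:2609.08640.
\bibitem{GST} I. Gallagher, L. Saint-Raymond, B. Texier, \emph{From Newton to
Boltzmann: hard spheres and short-range potentials}, EMS, Z\"urich, 2013.
\bibitem{HZZ} Z. Hao, X. Zhang, X. Zhao, \emph{Quantitative propagation of chaos and
fluctuations for kinetic McKean--Vlasov SDEs with singular interaction kernels},
arXiv:2607.13379.
\bibitem{JW1} N. Jiang, J. Wu, \emph{Quantitative propagation of chaos in total
variation for unregularized Vlasov--Riesz--Fokker--Planck systems}, arXiv:2609.23709.
\bibitem{JW2} N. Jiang, J. Wu, \emph{Quantitative propagation of chaos on arbitrary
finite time intervals for the three-dimensional repulsive
Vlasov--Poisson--Fokker--Planck equation}, arXiv:2610.40422.
\bibitem{KJ} N. Khoury, P.-E. Jabin, \emph{Quantitative estimates for mean-field
limits and correlation functions through a duality framework}, arXiv:2605.02058.
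\bibitem{La} D. Lacker, \emph{Hierarchies, entropy, and quantitative propagation of
chaos for mean field diffusions}, Probab. Math. Phys. 4 (2023).
\bibitem{NN} P. T. Nam, T. T. Nguyen, \emph{Propagation of chaos with singular
potentials: a weighted duality approach}, arXiv:2611.25687.
\bibitem{PPS} T. Paul, M. Pulvirenti, S. Simonella, \emph{On the size of chaos in the
mean field dynamics}, arXiv:1708.07701.
\bibitem{PS} M. Pulvirenti, S. Simonella, \emph{The Boltzmann--Grad limit of a hard
sphere system: analysis of the correlation error}, arXiv:1405.4676.
\end{thebibliography}
\end{document}
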